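\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\cO{{\mathcal O}}
\def\cJ{{\mathcal J}}
\def\cD{{\mathcal D}}
\def\cW{{\mathcal W}}
\def\cF{{\mathcal F}}
\def\cV{{\mathcal V}}
\def\eps{\varepsilon}
\def\app{{\rm app}}
\def\err{{\rm err}}
\newcommand{\ket}[1]{|#1\rangle}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\numberwithin{equation}{section}

\begin{document}

\title[Small data blow-up for NLS on flat tori]{Resonant wave mixing and blow-up from arbitrarily small data for the cubic Schr\"odinger equation on flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

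\begin{abstract}
We prove that small data global existence fails for the focusing cubic Schr\"odinger equation on flat tori. In every sufficiently large dimension $d$, and for a dense set of tori, there are trigonometric polynomials which are arbitrarily small in $H^s$, $s=cd^{3/2}$, and whose solutions blow up in finite time. The data are superpositions of plane waves, whose resonant interactions build a high frequency wave packet. This packet stays dispersed for a long time, then focuses and collapses. As an application, we show that for both signs of the nonlinearity and for a residual set of tori, arbitrarily small data in $H^s$ lead to arbitrarily large amplitudes.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
Consider the cubic nonlinear Schr\"odinger equation
\begin{equation}\label{eq:nls}
 i\partial_t u+\Delta u=\lambda|u|^2u,\qquad u(0)=u_0,\qquad \lambda\in\{\pm1\},
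\end{equation}
on a flat torus $\R^d/\Gamma$. A smooth datum generates a smooth solution, which continues as long as it stays bounded. For $s>d/2$, its lifespan $T^*(u_0)$ satisfies
\begin{equation}\label{eq:trivial}
 T^*(u_0)\ge C^{-1}\|u_0\|_{H^s}^{-2}.
\end{equation}
On this time scale, small solutions are described by weakly nonlinear geometric optics: the Fourier modes exchange mass through resonant quadruples, which are rectangles in frequency space. Carles, Dumas and Sparber \cite{CDS} justified this description in Wiener algebras, for arbitrarily many phases. They showed that new modes are created when $d\ge2$, and they derived instability results in Sobolev spaces of negative order. The present paper asks how far wave mixing can go. \emph{Can it turn an arbitrarily small smooth solution into a singular one?}

On $\R^d$, dispersion rules this out. On rectangular tori of dimension $d\le4$ it is ruled out by the conservation of mass and energy and the $H^1$ theory \cite{Bo93,HTT,KV}. On a torus of dimension $d\ge5$, neither argument applies. The question is a strong form of the problem of energy transfer to high frequencies \cite{Bo00}. It is also the Schr\"odinger counterpart of the instability problem for anti-de Sitter space \cite{BR,Mo}.

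Three groups of results are related to it. First, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} used chains of rectangles to construct small solutions on $\T^2$ whose higher Sobolev norms become large. See \cite{CF,GK,HPTV} for further cascades, \cite{GG} for irrational tori, and the recent preprint \cite{Chen} for infinite cascades on the square torus. These constructions do not produce singularities. Second, normal forms give stability over long times under non-resonance conditions; see for instance \cite{BG,FGL}. Third, blow-up is known for large data. In the focusing case it follows from the virial argument of Glassey \cite{Gl}, extended to star-shaped domains by Kavian \cite{Ka}. For energy supercritical defocusing equations, see \cite{MRRS} on $\R^d$ and \cite{OAI} on $\T^{12}$. Concentration can make such data small in $H^s$ only for $s$ below the scaling exponent, which is $d/2-1$ for \eqref{eq:nls}. We are not aware of an earlier example of blow-up for \eqref{eq:nls} from data which are small at or above this exponent.

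\subsection{A formal computation}\label{sec:formal}
Write the torus as $\T^d=\R^d/2\pi\Z^d$ with a constant metric, so that $-\Delta$ has symbol a positive definite quadratic form $Q$. Superpose three kinds of waves: a constant \emph{carrier} $a$, some \emph{pumps} $b_pe^{ip\cdot x}$, and a \emph{probe} $\sum y_\xi e^{i\xi\cdot x}$, with $|y_\xi|\ll|b_p|\ll a\ll1$. As in the two-mode formulas of \cite{CDS}, the carrier rotates with frequency $\lambda a^2$, and any other mode $\xi$ with frequency $Q(\xi)+2\lambda a^2$. The product $2\lambda ab_py_\xi$ therefore drives the mode $\xi+p$ resonantly when
\begin{equation}\label{eq:formal}
 Q(\xi+p)-Q(\xi)-Q(p)=\lambda a^2 .
\end{equation}
Suppose that the pumps themselves take part in no such resonance. Then they stay frozen for times much longer than $(a|b_p|)^{-1}$, and the probe solves a \emph{linear} equation on the graph defined by \eqref{eq:formal}.

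We take for $Q$ a generic combination of many integer quadratic forms, so that \eqref{eq:formal} splits into many integer equations. This leaves enough freedom to prescribe the graph. With pumps of frequency at most $P^3$, we carry the probe from a single mode to a prescribed wave packet with frequencies of size $P^K$ and $P^{2K}$, where $K$ is of order $\sqrt d$. This packet has very small mass, but it is large for the critical scaling. Since the torus is irrational, it does not concentrate while it is being built, so its self-interaction is negligible. It then focuses, and a virial argument gives blow-up.

Several ideas are borrowed. The use of a graph as a clock which runs a sequence of operations is due to Feynman \cite{Fe}, and we use the couplings for perfect state transfer of \cite{CDEL}. Tao \cite{Tao} programmed a blow-up by designing the nonlinearity of an equation; here only the flat metric and the data are designed. Long time Strichartz estimates on generic tori go back to \cite{DGG}.

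\subsection{Main result}

\begin{theorem}\label{theo:main}
There exist $c>0$ and $d_0$ such that the following holds for $d\ge d_0$, $s=cd^{3/2}$ and $\lambda=-1$. For a dense set of lattices $\Gamma\subset\R^d$, there are trigonometric polynomials $u_{0,n}\neq0$ on $\R^d/\Gamma$ such that
\[
 \|u_{0,n}\|_{H^s}\to0,\qquad T^*(u_{0,n})\le\|u_{0,n}\|_{H^s}^{-21/10}<\infty .
\]
\end{theorem}

For large $d$, the exponent $s$ is far above $d/2$. The data thus tend to zero in the Wiener algebra, and in $C^k$ for $k<s-d/2$. The blow-up time is close to the lower bound \eqref{eq:trivial}.

\begin{remark}
The dimension $d_0$ is very large and the tori are special. The proof says nothing about the square torus, on which a wave packet refocuses at every period. Nor does it give data tending to zero in $C^\infty$ on a fixed torus.
\end{remark}

\subsection{An application to instability}
The sign of $\lambda$ matters only in the last step of the proof. For both signs, the zero solution is unstable in the following strong sense.

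\begin{theorem}\label{theo:instab}
Let $d$ and $s$ be as in Theorem~\ref{theo:main}, and $\lambda\in\{\pm1\}$. For a dense $G_\delta$ set of lattices $\Gamma$, there are smooth solutions $u_n$ of \eqref{eq:nls} on $[0,t_n]\times\R^d/\Gamma$ such that
\[
 \|u_n(0)\|_{H^s}\to0,\qquad \|u_n(t_n)\|_{L^\infty}\to\infty .
\]
\end{theorem}

\subsection{Structure of the paper}
We define the torus and study its resonances in \S\ref{sec:res}. In \S\ref{sec:ampl} we choose the pumps and solve the amplitude system of the probe. Function spaces are introduced in \S\ref{sec:frame}, and the approximation is justified in \S\ref{sec:justif}. Both theorems are proved in \S\ref{sec:blow}. Apart from the local theory of smooth solutions, the proofs are self-contained.

\section{The torus and its resonances}\label{sec:res}

\subsection{Parameters}
Fix a large integer $K$ and put $D=K^2$. Let
\[
 P_1=2,\qquad P_{n+1}=P_n^{12KD+1},\qquad \theta_*=\sum_{n\ge1}P_n^{-1}.
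\]
The asymptotic parameter $P$ runs through the sequence $(P_n)$, and all statements are meant for $P$ large. Put $N=P^K$, and let $P'\le P$ be the integer part of $P\theta_*$. Define $a>0$ by
\begin{equation}\label{eq:a}
 (3/2)^Da^2=P\theta_*-P'\in[N^{-12D},2N^{-12D}],
\end{equation}
and set
\begin{gather*}
 \delta=N^{-D/4},\qquad \gamma=N^{-5D},\qquad T=\frac{P^{10D}}{a^2\delta},\qquad t_0=N^{-3},\\
 \cV=N^{32D},\qquad \eps=P^{D/2}N^2\cV^{-1/2}.
\end{gather*}
The carrier, the pumps and the probe will have sizes $a$, $a\delta$ and $\eps$. The probe will focus at time $T$.

We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $P$; this constant may depend on $K$ and on the torus. We write $A\lessapprox B$ if $A\lesssim P^{CD}B$ with an \emph{absolute} constant $C$. Only finitely many such exponents occur, and $\delta=P^{-KD/4}$. We can therefore fix $K$ so large that each of these factors $P^{CD}$ is less than $\delta^{-1/10}$. Note that
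\begin{equation}\label{eq:param}
 a^2\delta T\lessapprox1,\quad T\le N^{13D},\quad a\lesssim\gamma\delta^4,\quad \eps\le a\delta^2,\quad \eps\cV^{1/2}\lessapprox1 .
\end{equation}

\subsection{The metric}
We give names to the coordinates of $\xi\in\Z^d$, and write $|\xi|=\max|\xi_i|$. The set $\cW$ of \emph{work coordinates} consists of the following, each with a level $\ell$.
\begin{itemize}
\item \emph{Focusing coordinates} $j\in\cD=\cO\cup\cJ$, with $\#\cO=D$ and $\#\cJ=30D$. Their level is $2K$ on $\cO$ and $K$ on $\cJ$. We put $n_j=N^2$ on $\cO$ and $n_j=N$ on $\cJ$.
\item \emph{Reservoirs} $h_0,\dots,h_{2K-1}$, with $\ell(h_i)=i$.
\item A \emph{switch} $g(\alpha)$, of level $0$, for each coordinate $\alpha$ of positive level.
\item A \emph{flag} $o(j)$, of level $0$, for each $j\in\cD$.
\end{itemize}
Reservoirs and switches are called \emph{auxiliary}. If $\ell(\alpha)>0$, we write $\alpha^-=h_{\ell(\alpha)-1}$. For $\alpha\in\cW$, define
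\[
 E_\alpha(\xi)=\xi_\alpha^2+\xi_{g(\alpha)}\xi_{\alpha^-}\ \text{ if }\ell(\alpha)>0,\qquad E_\alpha(\xi)=\xi_\alpha^2\ \text{ if }\ell(\alpha)=0 .
\]
The other coordinates are the \emph{control coordinates}:
\begin{itemize}
\item four coordinates denoted by $0$ (the \emph{tag}), $\ast$, $\sharp$ and $\flat$;
\item for each of the four \emph{banks} $\beta\in\{0,2\}\times\{1,2\}$, the coordinates $(\beta,l)$ with $0\le l\le4D$, and the coordinates $(\beta,\alpha)$ with $\alpha\in\cW$.
\end{itemize}
Thus $\#\cW\le94D$ and $d\le500D$. Let $\cF$ be the family of integer quadratic forms
\begin{align*}
 F_i(\xi)&=\xi_i^2&&(i\text{ a control coordinate}),\\
 F_\alpha(\xi)&=E_\alpha(\xi)+\sum_\beta\xi_{\beta,0}\,\xi_{\beta,\alpha}&&(\alpha\in\cW),\\
 G_l(\xi)&=\sum_{n\in\{0,2\}}\big(\xi_{(n,1),0}\,\xi_{(n,2),l}-\xi_{(n,2),0}\,\xi_{(n,1),l}\big)&&(1\le l\le4D).
\end{align*}
The symbol of $-\Delta$ is
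\[
 Q(\xi)=\sum_{F\in\cF}\theta_FF(\xi)+\xi_0(\theta_*\xi_\sharp-\xi_\flat).
\]
We write $\theta_i$ for $\theta_{F_i}$. We take $\theta_i\in[3d,4d]$ for switches, $\theta_i\in[5d^2,6d^2]$ for control coordinates, and $\theta_F\in[1,2]$ otherwise. Then $Q$ is positive definite. Indeed, $2|\xi_{g(\alpha)}\xi_{\alpha^-}|\le2d\xi_{g(\alpha)}^2+\xi_{\alpha^-}^2/(2d)$. The other cross terms involve only control coordinates; there are at most $d$ of them, with coefficients at most $4d$. Note that focusing coordinates and flags enter $Q$ only through their squares.

To choose $\theta=(\theta_F)$, put, for $j\in\cD$,
\[
 \Sigma_n(t)=\sup_{x,\ n'\le n}\Big|\sum_{k=1}^{n'}e^{i(kx-k^2t)}\Big|,\qquad
 S_j(t)=1+\frac{\Sigma_{n_j}(\theta_jt)+\Sigma_{n_j}(4\theta_jt)}{\sqrt{n_j}} .
\]
Expanding the square and summing geometric series gives Weyl's inequality
\begin{equation}\label{eq:weyl}
 \Sigma_n(t)^2\le n+2\sum_{h=1}^n\min\big(n,|\sin ht|^{-1}\big).
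\end{equation}

\begin{lemma}\label{lem:theta}
For almost every $\theta$ the following holds.\\
$1.$ For all integers $k$, $k'$ and $(k_F)_{F\in\cF}\neq0$,
\[
 \Big|\sum_Fk_F\theta_F+k\theta_*+k'\Big|\gtrsim\Big(\langle k\rangle\langle k'\rangle\prod_F\langle k_F\rangle\Big)^{-2}.
\]
$2.$ For all large $P$,
\[
 \int_{t_0}^{N^{13D}}\prod_{j\in\cD}S_j(t)^2\,dt\lessapprox N^{31D},\qquad
 \int_{|t|\le N^{13D}}\prod_{j\in\cJ}S_j(t)\,dt\lessapprox N^{15D}.
\]
\end{lemma}

\begin{proof}
Regard the $\theta_F$ as independent uniform random variables. The right hand side in the first point is summable over all integers. Hence the probability that one of these inequalities fails with constant $c$ is $O(c)$.

The mean of $\min(n,|\sin\theta t|^{-1})$ over $\theta\in[1,2]$ is $O(\log n+1/|t|)$. By \eqref{eq:weyl},
\[
 \mathbb E\,S_j(t)^2\lesssim\Big(1+\frac1{n_j|t|}\Big)\log N .
\]
For $|t|\ge1$ we use this for every $j$. For $|t|\le1$ we use it for $j\in\cO$, and we use the trivial bound $S_j^2\lesssim N$ for $j\in\cJ$. The two integrals thus have means $\lessapprox N^{31D}$ and $\lessapprox N^{15D}$. Each exceeds $P$ times its mean with probability at most $1/P$, and the Borel--Cantelli lemma applies.
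\end{proof}

We fix such a $\theta$. From now on the torus is fixed; it does not depend on $P$ or $\lambda$.

\subsection{Resonant quadruples}
We consider solutions which are odd in each variable $x_j$, $j\in\cO$. This symmetry is preserved by \eqref{eq:nls}. With the normalized measure on $\T^d$, an orthonormal basis of such functions is
\[
 e_\xi=\prod_{j\in\cO}\sqrt2\sin(\xi_jx_j)\prod_{k\notin\cO}e^{i\xi_kx_k},\qquad
 \xi\in\Lambda=\{\xi\in\Z^d:\ \xi_j\ge1\text{ for }j\in\cO\}.
\]
We identify functions with their coefficients in this basis. Let $\kappa\in\Lambda$ be equal to $1$ on $\cO$ and to $0$ elsewhere. It is the unique minimizer of $Q$ on $\Lambda$, and $ae_\kappa$ is our carrier. Put
\[
 c_\kappa=\int e_\kappa^4=(3/2)^D,\qquad
 c_\xi=2\int e_\kappa^2|e_\xi|^2=2\,(3/2)^{\#\{j\in\cO:\ \xi_j=1\}}\quad(\xi\ne\kappa),
\]
and $\Omega_\xi=Q(\xi)+\lambda a^2c_\xi$.

\begin{definition}
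A quadruple $(\xi^1,\xi^2,\xi^3,\xi^4)\in\Lambda^4$ \emph{interacts} if its \emph{coefficient} $\int e_{\xi^1}\bar e_{\xi^2}e_{\xi^3}\bar e_{\xi^4}$ is not zero. Its \emph{defects} are the integers
\[
 k_F=F(\xi^4)-F(\xi^3)+F(\xi^2)-F(\xi^1),\qquad F\in\cF,
\]
and its \emph{detuning} is $\nu=\Omega_{\xi^4}-\Omega_{\xi^3}+\Omega_{\xi^2}-\Omega_{\xi^1}$. It is \emph{resonant} if it interacts and all its defects vanish.
\end{definition}

A vector $m\in\Z^{\cW}$ is a \emph{move} if it is supported on one coordinate $\alpha$ which is not a switch, and on the switch of $\alpha$ if there is one, with $|m_\alpha|\le2$ and $|m_{g(\alpha)}|\le P$. If $\alpha\in\cO$, we also require $m_\alpha$ to be even. A vector $p\in\Z^d$ is \emph{admissible} if its work part is a move, $|p|\le P^3$, $p_\ast\ne0$, and $p_i=0$ for $i\in\cO\cup\{0\}$.

For admissible $p$, we draw an \emph{arrow} $\xi\xrightarrow{p}\xi'$ when $(\xi,\kappa,\kappa+p,\xi')$ is resonant. Since $2\sin^2x=1-\cos2x$, this means
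\begin{equation}\label{eq:arrow}
\begin{gathered}
 \xi'_i=\xi_i+p_i\quad(i\notin\cO),\qquad \xi'_j-\xi_j\in\{0,\pm2\}\quad(j\in\cO),\\
 F(\xi')=F(\xi)+F(p)\quad(F\in\cF).
\end{gathered}
\end{equation}
For the forms $F_i$, the last condition reads
\begin{equation}\label{eq:disjoint}
 \xi_ip_i=0\quad\text{for every control coordinate }i.
\end{equation}
We measure frequencies by
\[
 \rho(\xi)=\max\Big(1,\max_i\frac{|\xi_i|}{R_i}\Big),\qquad
 R_i=\begin{cases}P^4&\text{for control coordinates},\\ P^8(4P)^{\ell(i)}&\text{for }i\in\cW.\end{cases}
\]
Note that $\prod_iR_i\lessapprox\cV$ and $\max R_i\le N^3$.

\begin{lemma}\label{lem:div}
Consider an interacting quadruple. Assume either that its four vectors satisfy $|\xi^k|\le P^4$, or that it has the form $(\xi,\kappa,\kappa+p,\xi')$, with $p$ admissible or zero and $\rho(\xi),\rho(\xi')\le2P$. If $|\nu|<\gamma$, then it is resonant.
\end{lemma}

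\begin{proof}
We have $\nu=\sum k_F\theta_F+k\theta_*+k'+O(a^2)$, with integers $|k|,|k'|\le P^{20}$. In the first case, all defects are at most $P^{20}$. In the second case this remains true, except for the forms $F_\alpha$ where $\alpha$ is in $\cO$, is a reservoir, or is the possible index $j\in\cJ$ with $(p_j,p_{g(j)})\ne0$. There are at most $D+2K+1$ such forms, and their defects are at most $P^{20}N^2$. In both cases $\langle k\rangle\langle k'\rangle\prod\langle k_F\rangle\lessapprox N^{2D}$. If some defect is not zero, Lemma~\ref{lem:theta} gives $|\nu|\ge\gamma$.
\end{proof}

\begin{lemma}\label{lem:carrier}
Consider a resonant quadruple.\\
$1.$ If at least two of its vectors equal $\kappa$, then $\{\xi^1,\xi^3\}=\{\xi^2,\xi^4\}$.\\
$2.$ If exactly one of them equals $\kappa$, and all four have tag zero, then $|\nu|\ge2^{-D}a^2$.
\end{lemma}

\begin{proof}
If all tags vanish, the alternating sum of the $Q(\xi^k)$ is zero. In the second case, $2^D\nu/a^2$ is then an odd integer, because $2^Dc_\kappa$ is odd and $2^Dc_\xi$ is even for $\xi\ne\kappa$.

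For the first point there are two cases, up to symmetry. If $\xi^1=\xi^3=\kappa$, the form $\xi_0^2$ shows that all tags vanish. Hence $Q(\xi^2)+Q(\xi^4)=2Q(\kappa)$, and $\xi^2=\xi^4=\kappa$. If $\xi^1=\xi^2=\kappa$, then $\xi^3$ and $\xi^4$ agree outside $\cO$, and the forms $F_j$ show that they agree on $\cO$.
\end{proof}

The next lemma will prevent errors from being carried far beyond the frequencies of the probe.

\begin{lemma}\label{lem:confine}
If $\xi\xrightarrow{p}\xi'$, then $\rho(\xi')=\rho(\xi)$.
\end{lemma}

\begin{proof}
It suffices to show that $|\xi_i|,|\xi'_i|\le R_i\rho(\xi)/2$ whenever $\xi_i\ne\xi'_i$. For control coordinates this follows from \eqref{eq:disjoint}. For $\alpha\in\cW$, the form $F_\alpha$ gives
\[
 (\xi'_\alpha)^2-\xi_\alpha^2=p_\alpha^2-\big[\xi_{g(\alpha)}p_{\alpha^-}+p_{g(\alpha)}\xi_{\alpha^-}\big]-\sum_\beta(\xi_{\beta,0}\,p_{\beta,\alpha}+p_{\beta,0}\,\xi_{\beta,\alpha}),
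\]
where the bracket is absent at level $0$. The right hand side has modulus at most
\[
 \big(P^2+[2P^8+PR_{\alpha^-}]+8P^7\big)\rho(\xi)\le R_\alpha\rho(\xi)/2 .
\]
If $\xi_\alpha\ne\xi'_\alpha$, this bounds $|\xi_\alpha+\xi'_\alpha|$. Since $|\xi_\alpha-\xi'_\alpha|\le P$, the claim follows.
\end{proof}

\section{Design of the amplitude system}\label{sec:ampl}

\subsection{The target profile}
For $j\in\cD$, let $e_k(x)$ denote $\sqrt2\sin kx$ if $j\in\cO$, and $e^{ikx}$ if $j\in\cJ$. Fix a non-zero $\chi\in C_c^\infty(]0,1[)$, and put
\[
 f_j(t,x)=C_j\sum_{k\text{ odd}}(-1)^{(k-1)/2}\chi(k/n_j)\,e^{i\theta_jk^2(T-t)}e_k(x).
\]
The constant $C_j$, of order $n_j^{-1/2}$, makes the $L^2$ norm equal to $1$. This free wave focuses at time $T$, at the points where $\cos x=0$.

\begin{lemma}\label{lem:f}
Let $\sigma=T-t\ge0$. Then
\[
 \|f_j(t)\|_{L^\infty}\lesssim S_j(\sigma),\qquad \|f_j(t)\cos x\|_{L^2}+\|f_j(t)\|_{L^1}^2\lesssim n_j^{-1}+n_j\sigma .
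\]
If $j\in\cO$ and $0<\sigma\le t_0$, then moreover
\[
 \|f_j(t)\|_{L^\infty}^2\lesssim\frac{\log N}{N^2\sigma},\qquad |\partial_xf_j(t,0)|+|\partial_xf_j(t,\pi)|\lesssim1 .
\]
\end{lemma}

\begin{proof}
The $L^\infty$ bounds follow from summation by parts and \eqref{eq:weyl}. Let $r=n_j^{-1}+n_j\sigma$. The $l$-th differences of $\chi(k/n_j)e^{i\theta_jk^2\sigma}$ are $O(r^l)$. Since $2e_k\cos x=e_{k+1}+e_{k-1}$, we get $\|f_j\cos x\|_{L^2}\lesssim r$. The Cauchy--Schwarz inequality with the weight $r+|\cos x|$ gives $\|f_j\|_{L^1}^2\lesssim r$. In the last estimate, $r\lesssim1/N$ and the sums are alternating. Three summations by parts bound them by $Cn_j^{3/2}r^3\lesssim1$.
\end{proof}

We denote the basis vectors of $\ell^2$ spaces by $\ket{\cdot}$. With $\eta=N^{-20}$, the state that we shall build in the coordinates $j$ and $o(j)$ is
\[
 \tilde f_j=\sqrt{1-\eta^2}\,f_j(0)\otimes\ket1+\eta\,\ket{n_j-1}\otimes\ket2 .
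\]

\subsection{Instructions}
A \emph{state} is a vector $\zeta\in\Z^{\cW}$ with $\zeta_j\ge3$ for $j\in\cD$.

\begin{definition}
An \emph{instruction} is a pair of states $I=(\zeta^0,\zeta^1)$ such that $\zeta^1-\zeta^0$ is a move, and $|E_\alpha(\zeta^1)-E_\alpha(\zeta^0)|\le P^2$ for all $\alpha\in\cW$. We put $U_I\ket\zeta=\ket{\zeta+\zeta^1-\zeta^0}$ if $\zeta$ agrees with $\zeta^0$ on the auxiliary coordinates and on the support of the move. Otherwise $U_I\ket\zeta=0$.
\end{definition}

The adjoint of $U_I$ corresponds to the reversed instruction. An instruction with $\zeta^0=\zeta^1$ is called \emph{idle}. One instruction cannot increase a large coordinate alone, because $E_\alpha$ would change too much. The reservoirs allow us to store this amount gradually.

\begin{lemma}\label{lem:incr}
Let $\alpha$ be a focusing coordinate or a reservoir, of level $\ell$. Let $k=2$ in the first case and $k=1$ in the second. Let $\zeta$ be a state whose switches are in $\{0,P\}$, with $0\le\zeta_\alpha\le4^{2K-\ell}P^\ell-k$. Assume that $\zeta$ vanishes on the switch of $\alpha$, on the reservoirs of level less than $\ell$, and on their switches. Then a sequence of at most $P^{\ell(\ell+1)/2}$ instructions increases $\zeta_\alpha$ by $k$ and restores all other coordinates. Its moves depend only on $\alpha$ and $\zeta_\alpha$.
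\end{lemma}

\begin{proof}
If $\ell=0$, one instruction suffices. If $\ell>0$, let
\[
 M=\Big\lfloor\frac{(\zeta_\alpha+k)^2-\zeta_\alpha^2}{P}\Big\rfloor\le4^{2K-\ell+1}P^{\ell-1},
\]
and proceed in four steps.
\begin{enumerate}
\item[(a)] Set the switch $g(\alpha)$ to $P$.
\item[(b)] Raise $\zeta_{\alpha^-}$ from $0$ to $M$, by the induction hypothesis.
\item[(c)] In a single move, increase $\zeta_\alpha$ by $k$ and reset $g(\alpha)$ to $0$.
\item[(d)] Undo the moves of (b).
\end{enumerate}
In (a), $E_{g(\alpha)}$ changes by $P^2$ and nothing else changes. In (c), $E_{g(\alpha)}$ changes by $P^2$, and $E_\alpha$ changes by less than $P$ by the choice of $M$. The forms $E_{\alpha'}$ with $(\alpha')^-=\alpha$ change by at most $P$. So all these moves are instructions. Their number is at most $2+2MP^{\ell(\ell-1)/2}\le P^{\ell(\ell+1)/2}$.
\end{proof}

\subsection{A program for the target profile}
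A \emph{program} of length $L$ is a graph with vertices $(n,\iota)$, where $0\le n\le L$ is the \emph{layer} and $\iota\in\{1,2\}$ is the \emph{track}. Values of the auxiliary coordinates are assigned to each vertex. An edge goes from a layer $n-1$ to the layer $n$, and two vertices are joined by at most one edge. Each edge carries a complex weight $\omega$ and an instruction $I$, whose two states have the auxiliary values assigned to the two ends. Let $A_n$ be the $2\times2$ matrix of the operators $\omega U_I$ from layer $n-1$ to layer $n$.

\begin{proposition}\label{prop:prog}
There are a program of even length $L<P^{4D}$, with weights of modulus at most $N^{20}$, and unit vectors $\psi_0,\dots,\psi_L$ on its layers, such that
\begin{equation}\label{eq:chain}
 A_n\psi_{n-1}=\psi_n,\qquad A_n^*\psi_n=\psi_{n-1}\qquad(1\le n\le L).
\end{equation}
The states in their supports have the assigned auxiliary values and satisfy $|\zeta_\alpha|\le R_\alpha$. The vector $\psi_0$ is a basis vector. The vector $\psi_L$ lies on track $1$ and equals $\bigotimes_{j\in\cD}\tilde f_j$, with zero auxiliary coordinates. Each $\psi_n$ is a combination, with coefficients of modulus at most $1$, of at most $N^2$ tensor products of basis vectors and of some of the $\tilde f_j$.
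\end{proposition}

\begin{proof}
We start on track $1$, with $\zeta_j=3$ for $j\in\cD$ and all other coordinates zero. We treat the $j\in\cD$ one after the other. The other focusing coordinates and flags are not moved while $j$ is treated, so they only contribute a fixed tensor factor.

Write $\sqrt{1-\eta^2}f_j(0)=\sum\varphi_k\ket k$ and $r_k=(1-\sum_{k'\le k}|\varphi_{k'}|^2)^{1/2}\ge\eta$. Note that $r_3=1$. We perform one round for each $k=3,5,\dots,n_j-3$. At the start of round $k$ the auxiliary coordinates vanish, track $1$ carries $r_k\ket k$, and track $2$ carries $\sum_{k'\le k}\varphi_{k'}\ket{k'}$.

On track $1$, run the steps (a)--(d) which increase $\zeta_j$ from $k$ to $k+2$. On track $2$, run the moves of (b) and (d), and stay idle during (a) and (c). Give these edges the weight $1$. For these layers \eqref{eq:chain} is clear.

Between (b) and (c), insert one more layer. Let $U$ be the operator of the instruction (c). It maps the auxiliary values of track $1$ to those of track $2$. Put $u_1=r_{k+2}/r_k$ and $u_2=\varphi_{k+2}/r_k$, so that $u_1\ge\eta$ and $u_1^2+|u_2|^2=1$. The new layer is
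\[
 A=\begin{pmatrix}u_1&-(\bar u_2/u_1)\,U^*\\ u_2U&1\end{pmatrix},
\]
with idle instructions on the diagonal. The incoming vector $(\psi',\psi'')$ satisfies $U^*U\psi'=\psi'$. It also satisfies $U^*\psi''=0$, because track $2$ has no component with $\zeta_j=k+2$. Hence
\[
 A(\psi',\psi'')=(u_1\psi',\,\psi''+u_2U\psi'),\qquad A^*A(\psi',\psi'')=(\psi',\psi'').
\]
So \eqref{eq:chain} holds, and the round ends with the vector required to start the next one.

After the last round, track $1$ carries $\eta\ket{n_j-1}$. Add a layer with two edges of weight $1$, both ending on track $1$. The edge from track $2$ moves the flag $o(j)$ from $0$ to $1$, and the edge from track $1$ moves it from $0$ to $2$. Their ranges are orthogonal, so \eqref{eq:chain} holds. Track $1$ now carries $\tilde f_j$, and we pass to the next $j$.

Each round has at most $P^{3D}$ layers, so $L\lesssim N^2P^{3D}$. An idle layer makes $L$ even if necessary.
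\end{proof}

\subsection{From the program to wave vectors}
Give each layer $n$ a different label $(\mathrm{lab}_l(n))_{1\le l\le 4D}\in\{1,\dots,P\}^{4D}$. To each vertex $v=(n,\iota)$ we associate a vector $\mathbf c(v)$, supported on the control coordinates. Entries which are not specified are zero.

If $n$ is even, the bank of $v$ is $\beta(v)=(n\bmod4,\iota)$, and
\[
 \mathbf c(v)_{\beta(v),0}=1,\qquad \mathbf c(v)_{\beta(v),l}=\mathrm{lab}_l(n)\quad(1\le l\le4D).
\]
If $n$ is odd, we add up the vectors of the four vertices in the layers $n\pm1$, which occupy the four banks. We then set
\[
 \mathbf c(v)_\ast=\iota,\qquad\mathbf c(v)_\sharp=\lambda P,\qquad\mathbf c(v)_\flat=\lambda P'.
\]
Finally, consider an edge with even end $v_0$ and odd end $v_1$. Let $I=(\zeta^0,\zeta^1)$ be its instruction, reversed if necessary so that it goes from $v_0$ to $v_1$. Let $m$ be $\zeta^1-\zeta^0$ with its $\cO$-components replaced by zero. We set
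\begin{equation}\label{eq:absorb}
 \mathbf c(v_1)_{\beta(v_0),\alpha}=E_\alpha(m)-E_\alpha(\zeta^1)+E_\alpha(\zeta^0),\qquad\alpha\in\cW .
\end{equation}
Once this is done for all edges, we define the \emph{pump} of the edge as
\[
 p=\mathbf c(v_1)-\mathbf c(v_0)+m .
\]
The pumps are admissible and pairwise distinct. Let $\xi(v,\zeta)\in\Lambda$ be the vector $\mathbf c(v)+\zeta$, with its tag set to $1$. Through this map we regard the $\psi_n$ as orthonormal functions on $\T^d$. Their spectra lie in $\{\rho=1\}$.

\begin{lemma}\label{lem:compile}
Consider a mode $\xi(v,\zeta)$, where the state $\zeta$ has the auxiliary values assigned to $v$. The arrows of pumps which start or end at this mode are exactly those of the form
\[
 \xi(v_0,\zeta')\xrightarrow{p}\xi(v_1,\zeta''),\qquad U_I\ket{\zeta'}=\ket{\zeta''},
\]
where $v_0$, $v_1$, $I$ and $p$ belong to one edge. Their detuning is zero. Their coefficient is $-1/2$ if $I$ moves a coordinate in $\cO$, and $1$ otherwise.
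\end{lemma}

\begin{proof}
Let $p$ be the pump of an edge with ends $v_0,v_1$. Suppose that a $p$-arrow starts at $\xi(v,\zeta)$. By \eqref{eq:disjoint} for the coordinate $\ast$, the vertex $v$ is even. Since $p$ occupies all banks except $\beta(v_0)$, \eqref{eq:disjoint} also gives $\beta(v)=\beta(v_0)$. Up to sign, the defect of $G_l$ is then the difference of the $l$-th labels of $v$ and $v_0$. Hence $v=v_0$.

Suppose that a $p$-arrow ends at $\xi(v,\zeta)$. By \eqref{eq:disjoint}, $\mathbf c(v)$ agrees with $p$ on each control coordinate where $p$ is not zero. So $v$ is odd, and it has the same track and the same neighboring layers as $v_1$. Hence $v=v_1$.

Now consider two modes of tag $1$, with control parts $\mathbf c(v_0)$, $\mathbf c(v_1)$ and work parts $\zeta'$, $\zeta''$. The conditions \eqref{eq:arrow} for the forms $F_i$ and $G_l$ hold. By \eqref{eq:absorb}, the condition for $F_\alpha$ reads
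\[
 E_\alpha(\zeta'')-E_\alpha(\zeta')=E_\alpha(\zeta^1)-E_\alpha(\zeta^0).
\]
One of the two modes has the assigned auxiliary values. Since $\zeta''-\zeta'=m$ outside $\cO$, so has the other. The cross terms therefore cancel, and the condition becomes
\[
 (\zeta''_\alpha)^2-(\zeta'_\alpha)^2=(\zeta^1_\alpha)^2-(\zeta^0_\alpha)^2 .
\]
For $\alpha\in\cO$, the sign of this number determines $\zeta''_\alpha-\zeta'_\alpha\in\{0,\pm2\}$. So $\zeta''-\zeta'=\zeta^1-\zeta^0$, and the condition says that $\zeta'=\zeta^0$ on the support of the move. This is the definition of $U_I$.

All $\cO$-components of the two modes are at least $3$. This gives the value of the coefficient, and $c_\xi=2$ for both modes. Since $c_{\kappa+p}=2c_\kappa$, the detuning is $\lambda(P\theta_*-P')-\lambda c_\kappa a^2$, which vanishes by \eqref{eq:a}.
\end{proof}

\subsection{Solution of the amplitude system}
Given amplitudes $b_p$, let $H$ be the self-adjoint operator whose entry from $\xi$ to $\xi'$, for each arrow $\xi\xrightarrow{p}\xi'$, is $2\lambda ab_p$ times the coefficient of the arrow. Put
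\[
 J_n=\frac{\pi}{2T}\sqrt{n(L+1-n)} .
\]
Consider an edge of weight $\omega$ from layer $n-1$ to layer $n$. Choose $b_p$ so that the entry of the arrows in Lemma~\ref{lem:compile} is $J_n\omega$ if $n$ is odd, and $J_n\bar\omega$ if $n$ is even. Then $\sum|b_p|\lesssim L^2N^{20}/(aT)$, so that
\begin{equation}\label{eq:b}
 \sum_p|b_p|\le a\delta .
\end{equation}
By Lemma~\ref{lem:compile} and \eqref{eq:chain}, $H\psi_n=J_{n+1}\psi_{n+1}+J_n\psi_{n-1}$. Differentiation shows that
\begin{equation}\label{eq:yapp}
 y_\app(t)=\eps\sum_{n=0}^L\binom Ln^{1/2}\Big(\cos\frac{\pi t}{2T}\Big)^{L-n}\Big(-i\sin\frac{\pi t}{2T}\Big)^n\psi_n
\end{equation}
solves $i\dot y_\app=Hy_\app$; compare \cite{CDEL}. It goes from $\eps\psi_0$ at time $0$ to $\pm\eps\psi_L$ at time $T$. Our initial datum is
\begin{equation}\label{eq:data}
 u_0=ae_\kappa+\sum_pb_pe_{\kappa+p}+\eps\psi_0 .
\end{equation}
Its frequencies are at most $P^3$. By \eqref{eq:param} and \eqref{eq:b},
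\begin{equation}\label{eq:small}
 \|u_0\|_{H^s}\lesssim a+a\delta P^{3s}\lesssim a\qquad\text{for }0\le s\le K^3/12 .
\end{equation}

\section{Analytical framework}\label{sec:frame}

\subsection{Function spaces}
For the carrier and the pumps we use the weighted Wiener norm $\|g\|_W=\sum e^{|\xi|/P^3}|g_\xi|$. The probe becomes large in this norm, so it requires other spaces. Let
\[
 \mu(\rho)=\min(\rho,P)^r\max(1,\rho/T)^r,\qquad \|g\|_X^2=\sum_{\xi\in\Z^d}\mu(\rho(\xi))^2|\hat g(\xi)|^2 .
\]
Here $r\ge d$ depends only on $K$, and is so large that $\mu(\rho)\ge T\rho^d$ for $\rho\ge P$. The weight is constant for $P\le\rho\le T$, where we have no information on small divisors. Let $\Pi_n$, $n\ge0$, be the Fourier projector on $\{2^{n-1}<\rho\le2^n\}$, and put
\[
 \|g\|_Y=\sum_{n\ge0}\|\Pi_ng\|_{L^\infty}.
\]
The rank of $\Pi_n$ is $\lessapprox2^{nd}\cV$. By the Cauchy--Schwarz inequality,
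\begin{equation}\label{eq:bern}
\begin{aligned}
 \|g\|_Y&\lessapprox\cV^{1/2}\|g\|_X&&\text{for all }g,\\
 \|g\|_Y&\lessapprox T^{-1}\cV^{1/2}\|g\|_X&&\text{if $g$ has spectrum in }\{\rho>P\}.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:prod}
If $g_0$ has spectrum in $\{\rho\le3\}$, then $\|g_0g\|_X\lesssim\|g_0\|_{L^\infty}\|g\|_X$. A product of $k\in\{2,3\}$ factors, each equal to $g$ or $\bar g$, has $X$ norm $\lessapprox\|g\|_Y^{k-1}\|g\|_X$.
\end{lemma}

\begin{proof}
The function $\rho$ is even and subadditive, and $\mu(2\rho)\lesssim\mu(\rho)$. The first claim follows, since $\Pi_n(g_0\Pi_{n'}g)=0$ unless $|n-n'|\le3$. For the second, decompose each factor, and estimate the piece with the largest index in $L^2$. The projection $\Pi_n$ of the product has $L^2$ norm at most $k\|g\|_Y^{k-1}\sum_{n'\ge n-2}\|\Pi_{n'}g\|_{L^2}$. For $n'\ge n-2$ we have $\mu(2^n)/\mu(2^{n'})\lesssim\min(1,T2^{n-n'})$. Schur's test gives the claim, with a loss $\log T$.
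\end{proof}

\subsection{Action of the linear group}
Put $\varpi=2c_\kappa\sum|b_p|^2\lesssim a^2\delta^2$, and define
\[
 \mathcal U(t)e_\xi=e^{-it(\Omega_\xi+\lambda\varpi)}e_\xi,\qquad w_\app(t)=\mathcal U(t)y_\app(t).
\]
Note that $\|w_\app(t)\|_X=\eps$.

\begin{lemma}\label{lem:stri}
We have
\[
 \|\mathcal U(t)g\|_{L^2([0,T];Y)}\lessapprox\cV^{1/2}\|g\|_X,\qquad
 \|w_\app\|_{L^2([0,T-t_0];L^\infty)}\lessapprox\delta^2 .
\]
\end{lemma}

\begin{proof}
The mode $\kappa$ is harmless, since $T\le\cV$. Cut the other modes into tiles, on which the $\cJ$-coordinates lie in a cube of side $N$ and the other coordinates are fixed. On a tile, $\Omega_\xi-\sum_{j\in\cJ}\theta_j\xi_j^2$ is constant. The kernel of the free evolution on such a cube is bounded by $N^{15D}\prod_{j\in\cJ}S_j(t)$. By the $TT^*$ argument, Young's inequality in time and Lemma~\ref{lem:theta}, a function $g$ with spectrum in one tile satisfies
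\[
 \|\mathcal U(t)g\|^2_{L^2([0,T];L^\infty)}\lessapprox N^{30D}\|g\|_{L^2}^2 .
\]
The number of tiles which meet $\{\rho\le2^n\}$ is $\lessapprox2^{nd}\cV N^{-30D}$. The first estimate follows by summing over the tiles with the Cauchy--Schwarz inequality, and then over $n$.

On the tensor products of Proposition~\ref{prop:prog}, $\mathcal U(t)$ acts factor by factor. By \eqref{eq:yapp} and Lemma~\ref{lem:f},
\[
 \|w_\app(t)\|_{L^\infty}\lesssim\eps LN^2\prod_{j\in\cD}S_j(T-t).
\]
By Lemma~\ref{lem:theta}, the integral of the square is $\lessapprox\eps^2N^{31D}\lessapprox N^{-D}=\delta^4$.
\end{proof}

\section{Rigorous justification of the approximation}\label{sec:justif}

\subsection{The carrier and the pumps}
Let $\Pi$ be the projector on $\{|\xi|\le P^4\}$, and let $z$ solve the ordinary differential equation
\[
 i\partial_tz+\Delta z=\lambda\Pi(|z|^2z),\qquad z(0)=ae_\kappa+\sum_pb_pe_{\kappa+p}.
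\]
The solution is global, its $L^2$ norm is conserved, and all its modes have tag zero.

\begin{proposition}\label{prop:z}
For $0\le t\le T$, we have $\|z(t)-\mathcal U(t)z(0)\|_W\lessapprox a\delta^2$.
\end{proposition}

\begin{proof}
Let $Z=\mathcal U(-t)z$, and let $Z'$ be $Z$ without its $\kappa$-component. By \eqref{eq:b}, $\|Z'(0)\|_W\le3a\delta$. By continuity, it suffices to prove the estimate on an interval where $\|Z'\|_W\le4a\delta$. We have
\[
 i\lambda\dot Z_\xi=-(a^2c_\xi+\varpi)Z_\xi+\sum C\,e^{i\nu t}Z_{\xi^1}\bar Z_{\xi^2}Z_{\xi^3}.
\]
The sum is over the interacting quadruples $(\xi^1,\xi^2,\xi^3,\xi)$, with coefficient $C$ and detuning $\nu$. Any part of this sum is a bounded trilinear map for the norm $W$. In particular $\|\dot Z\|_W\lesssim a^3$.

For non-resonant quadruples, $|\nu|\ge\gamma$ by Lemma~\ref{lem:div}. After an integration by parts, their contribution to $Z(t)-Z(0)$ is $\lesssim(a^3+Ta^5)/\gamma\lesssim a\delta^2$. Let $\tilde Z$ be $Z$ minus this contribution. By Lemma~\ref{lem:carrier},
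\begin{align}
 i\lambda\dot{\tilde Z}_\xi&=\big(c_\xi(|Z_\kappa|^2-a^2)-\varpi\big)Z_\xi+B_\xi(t,Z)+B'_\xi\qquad(\xi\ne\kappa),\label{eq:Z1}\\
 i\lambda\dot{\tilde Z}_\kappa&=\Big(c_\kappa(|Z_\kappa|^2-a^2)+\sum_{\xi\ne\kappa}c_\xi|Z_\xi|^2-\varpi\Big)Z_\kappa+B'_\kappa .\label{eq:Z2}
\end{align}
Here $B'$ is cubic in $Z'$, so $\|B'\|_W\lesssim a^3\delta^3$. The term $B$ has one factor $Z_\kappa$ or $\bar Z_\kappa$, is quadratic in $Z'$, and only contains detunings $|\nu|\ge2^{-D}a^2$. The conservation of mass reads
\begin{equation}\label{eq:Zmass}
 |Z_\kappa|^2-a^2=\|Z'(0)\|_{L^2}^2-\|Z'(t)\|_{L^2}^2=O(a^2\delta^2).
\end{equation}
Hence $\|\dot{\tilde Z}\|_W\lesssim a^3\delta^2$.

We integrate \eqref{eq:Z1}. The first and last terms contribute $O(Ta^3\delta^3)$. Replacing $Z$ by $\tilde Z$ in $B$ costs $O(Ta^2\delta\cdot a\delta^2)$. An integration by parts gives
\[
 \Big\|\int_0^tB(t',\tilde Z)\,dt'\Big\|_W\lesssim a^{-2}\big(a^3\delta^2+Ta^2\delta\cdot a^3\delta^2\big).
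\]
Since $a^2\delta T\lessapprox1$, we obtain $\|Z'(t)-Z'(0)\|_W\lessapprox a\delta^2$. By \eqref{eq:Zmass} and the definition of $\varpi$, the parenthesis in \eqref{eq:Z2} is then $\lessapprox a^2\delta^3$. Therefore $|Z_\kappa-a|\lessapprox a\delta^2+Ta^3\delta^3\lessapprox a\delta^2$.
\end{proof}

In particular $\|z\|_W\lesssim a$ and $\|\partial_tz\|_W\lesssim aP^8$. The truncation error $z_{\rm res}=(1-\Pi)(|z|^2z)$ has spectrum in $\{P^4<|\xi|\le3P^4\}$. Because of the weight in $W$, this error and its first derivatives are $O(e^{-P/2})$ uniformly.

\subsection{The probe}

\begin{proposition}\label{prop:w}
For both signs of $\lambda$, the solution $u$ with datum \eqref{eq:data} exists on $[0,T-t_0]$. On this interval,
\[
 \|u-z-w_\app\|_X\le\delta^{4/5}\eps .
\]
\end{proposition}

\begin{proof}
Write $w=u-z=w_\app+w_\err$, so that $w_\err(0)=0$. Assume that on an interval $[0,t_1]\subset[0,T-t_0]$,
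\begin{equation}\label{eq:boot}
 \|w_\err\|_{L^\infty X}\le\delta^{4/5}\eps,\qquad\|w_\err\|_{L^2Y}\le\delta^{4/5}.
\end{equation}
We show that these norms are then $\lessapprox\delta\eps$ and $\lessapprox\delta$. Since $X\subset L^\infty$, the proposition follows by continuity. Call a term \emph{negligible} if its norm in $L^1([0,t_1];X)$ is $\lessapprox\delta\eps$. A term which is $\lessapprox a^2\delta^2\eps$ in $X$ at each time is negligible.

\smallskip
\noindent\emph{Step 1: reduction to a linear equation.} We have
\[
 i\partial_tw+\Delta w=\lambda\big(2|z|^2w+z^2\bar w+\mathcal N+z_{\rm res}\big),\qquad \mathcal N=2z|w|^2+\bar zw^2+|w|^2w .
\]
Since $z$ and $w_\app$ have spectrum in $\{\rho=1\}$, Lemma~\ref{lem:prod} gives
\[
 \|\mathcal N\|_X\lessapprox\big(a+\|w_\app\|_{L^\infty}+\|w_\err\|_Y\big)\big(\eps\|w_\app\|_{L^\infty}+\|w_\err\|_Y\|w_\err\|_X\big).
\]
We have $a\sqrt T\lessapprox\delta^{-1/2}$. By Lemma~\ref{lem:stri} and \eqref{eq:boot}, $\|\mathcal N\|_{L^1X}\lessapprox\delta^{-1/2}(\delta^2+\delta^{8/5})\eps$. So $\mathcal N$ is negligible, and so is $z_{\rm res}$.

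Write $\mathcal U(t)z(0)=z_0+z_1$, where $z_0$ is the carrier. By Proposition~\ref{prop:z} and \eqref{eq:b}, up to negligible terms, $2|z|^2w+z^2\bar w$ equals
\begin{equation}\label{eq:lin}
 2\big(|z_0|^2+2\RE\bar z_0z_1\big)w+\big(z_0^2+2z_0z_1\big)\bar w .
\end{equation}
The term $\varpi w$ is negligible as well. Thus $y=\mathcal U(-t)w$ solves $i\dot y=\mathcal A(t)y$ up to negligible terms, where $\mathcal A$ is $\R$-linear. It consists of the diagonal operator $-\lambda a^2c_\xi$, and of one entry for each interacting quadruple arising in \eqref{eq:lin}. Each such entry depends on time through the factor $e^{i\nu t}$, and joins two modes with $|\rho(\xi)-\rho(\xi')|\le1$. By Schur's test and \eqref{eq:b}, any collection of entries has norm $\lesssim a^2$ on $X$. Any collection of entries which involve $z_1$ has norm $\lesssim a^2\delta$.

\smallskip
\noindent\emph{Step 2: fast terms.} Split $\mathcal A=\mathcal A_{\rm fast}+\mathcal A_{\rm slow}$, where $\mathcal A_{\rm fast}$ contains the entries with $|\nu|\ge\gamma$. Dividing each entry by $i\nu$, we get a primitive $\mathcal M(t)$ of $-i\mathcal A_{\rm fast}$ with $\|\mathcal M\|\lesssim a^2/\gamma$. Let $\tilde y=y-\mathcal My$. Then
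\[
 i\dot{\tilde y}-\mathcal A_{\rm slow}\tilde y=(i\dot y-\mathcal Ay)+\mathcal A_{\rm slow}\mathcal My-i\mathcal M\dot y .
\]
This is negligible, since $a^2/\gamma\le\delta^2$.

\smallskip
\noindent\emph{Step 3: slow terms.} Write $\mathcal A_{\rm slow}=\mathcal H+\mathcal C+\mathcal K$. Here $\mathcal K$ collects the entries whose input or output is the mode $\kappa$. The operators $\mathcal H$ and $\mathcal C$ are the linear and antilinear parts of the rest.

The operator $\mathcal H(t)$ is self-adjoint on $L^2$. Its diagonal vanishes, by the definition of $c_\xi$. Its entries with an end in $\{\rho\le P\}$ are resonant by Lemma~\ref{lem:div}. By Lemma~\ref{lem:carrier} they involve a pump, so they are arrows. By Lemma~\ref{lem:confine} they preserve $\rho$.

An entry of $\mathcal C$ comes from a quadruple $(\kappa,\xi,\kappa+p,\xi')$ with $\xi,\xi'\ne\kappa$, where $p$ is a pump or zero. Since $|\nu|<\gamma$, we have $Q(\xi)+Q(\xi')\lesssim P^6$, hence $|\xi|,|\xi'|\le P^4$. By Lemma~\ref{lem:div} the quadruple is resonant, and the form $\xi_0^2$ shows that its tags vanish. By Lemma~\ref{lem:carrier}, $p\ne0$ and $|\nu|\ge2^{-D}a^2$.

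The entries of $\mathcal K$ are also resonant by Lemma~\ref{lem:div}, and their quadruples contain $\kappa$ twice. By Lemma~\ref{lem:carrier}, the only non-zero components of $\mathcal Ky$ are
\begin{equation}\label{eq:K}
\begin{aligned}
 (\mathcal Ky)_\kappa&=2\lambda c_\kappa a^2\RE y_\kappa+4\lambda c_\kappa a\sum_p\RE(\bar b_py_{\kappa+p}),\\
 (\mathcal Ky)_{\kappa+p}&=4\lambda c_\kappa ab_p\RE y_\kappa .
\end{aligned}
\end{equation}
Since $y_\app$ has tag $1$, we have $\mathcal Cy_\app=\mathcal Ky_\app=0$. By Lemma~\ref{lem:compile}, $\mathcal Hy_\app=Hy_\app$. Hence $q=\tilde y-y_\app$ solves $i\dot q=\mathcal A_{\rm slow}q$ up to negligible terms, and $\|q(0)\|_X\le\delta\eps$.

\smallskip
\noindent\emph{Step 4: the flow of $i\dot g=(\mathcal H+\mathcal C)g$ is uniformly bounded on $X$ for times in $[0,T]$.} This flow preserves the splitting into $\{\rho\le P\}$ and $\{\rho>P\}$. On the second set, $\mathcal C=0$. There the weights $\mu$ at the two ends of an entry have ratio $1+O(1/T)$. Since $\mathcal H$ is self-adjoint on $L^2$, we get $\frac{d}{dt}\|g\|_X^2\lesssim T^{-1}\|g\|_X^2$.

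On the first set, $\mathcal H$ is self-adjoint on $X$, and $\|\mathcal H\|+\|\mathcal C\|\lesssim a^2\delta$. Moreover $-i\mathcal C$ has a primitive $\mathcal M'$ with $\|\mathcal M'\|\lesssim\delta$. As in Step~2, $\tilde g=g-\mathcal M'g$ satisfies $\|i\dot{\tilde g}-\mathcal H\tilde g\|_X\lesssim a^2\delta^2\|\tilde g\|_X$. Since $a^2\delta^2T\le1$, Gronwall's lemma gives the claim.

\smallskip
\noindent\emph{Step 5: the carrier mode.} The masses of $u$ and $z$ are conserved, so $2\RE\langle w,z\rangle=\eps^2-\|w\|_{L^2}^2=O(\eps^2)$. Also $y_\app$ is orthogonal to $z(0)$. Proposition~\ref{prop:z} and \eqref{eq:param} then give $|\RE\langle q,z(0)\rangle|\lessapprox a\delta^2\eps$. If $q'$ denotes $q$ without its $\kappa$-component, this implies
\[
 |\RE q_\kappa|\lessapprox\delta\|q'\|_X+\delta^2\eps .
\]
Since $\|q\|_X\lesssim\eps$, the second line of \eqref{eq:K}, applied to $q$, is negligible. Step~4 and Duhamel's formula give $\|q'\|_X\lessapprox\delta\eps$. The first line of \eqref{eq:K} is then negligible too, so $|q_\kappa|\lessapprox\delta\eps$.

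\smallskip
\noindent\emph{Step 6: conclusion.} We have $w_\err=\mathcal U(t)(q+\mathcal My)$, hence $\|w_\err\|_X\lessapprox\delta\eps$. Let $q_{\rm low}$ be the part of $q$ in $\{\rho\le P\}$. On this set $\|\mathcal H+\mathcal C\|\lesssim a^2\delta$, so $\dot q_{\rm low}$ is negligible. Write $q_{\rm low}(t)=q_{\rm low}(0)+\int_0^t\dot q_{\rm low}$, and apply Lemma~\ref{lem:stri} with Minkowski's inequality. For $q-q_{\rm low}$ and $\mathcal My$, use \eqref{eq:bern}. By \eqref{eq:param},
\[
 \|w_\err\|_{L^2Y}\lessapprox\cV^{1/2}\eps\big(\delta+\sqrt T\,a^2/\gamma\big)\lessapprox\delta .\qedhere
\]
\end{proof}

\section{Proof of the blow-up and instability results}\label{sec:blow}

Throughout this section, $w=u-z$, $\sigma=T-t\in[0,t_0]$ and $\tau=N^{-4}$.

\subsection{The incoming wave}
By \eqref{eq:yapp}, $y_\app(T-t_0)=\pm\eps\psi_L+O(\eps L/T)$. Up to $O(\eta)$, $\psi_L$ is the product of the $f_j(0)$ and of a plane wave of frequency at most $P$ in the other variables. Proposition~\ref{prop:w} therefore gives
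\begin{equation}\label{eq:incoming}
 \|w(T-t_0)-\eps f(T-t_0)\|_X\lesssim N^{-20}\eps .
\end{equation}
Here $f$ solves $i\partial_tf+\Delta f=0$, and $f(t)$ is the product of the $f_j(t,x_j)$, $j\in\cD$, and of such a plane wave, of modulus $1$. By Lemma~\ref{lem:f},
\begin{equation}\label{eq:fbounds}
 \|f(t)\|_{L^\infty}^2\lesssim\cV\Big(\frac{\tau\log N}{\sigma}\Big)^D,\qquad \|f(t)\|_{L^1}^2\lesssim\cV^{-1}\Big(1+\frac\sigma\tau\Big)^D .
\end{equation}
The size of the probe was chosen so that
\begin{equation}\label{eq:size}
 \eps^2\tau\cV=P^D .
\end{equation}

\subsection{A virial estimate}
Since $w$ is odd in the variables $x_j$, $j\in\cO$, it vanishes on the boundary of the box $]0,\pi[^D\times\T^{d-D}$. As in \cite{Ka}, the boundary term in the virial identity then has a favorable sign.

\begin{lemma}\label{lem:virial}
Let $\lambda=-1$, and suppose that $u$ is smooth on $[0,T]$. Put $\phi(\sigma)=\sigma^2/(\sigma+\tau)$. Then
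\[
 \int_{T-t_0}^T\big(\tau^3\|w\|_{L^2}^2+\phi\|w\|_{L^4}^4\big)dt\lesssim\eps^2\tau\log N .
\]
\end{lemma}

\begin{proof}
We have $i\partial_tw+\Delta w+\partial_{\bar w}\mathcal G=0$, where
\[
 \mathcal G(t,x,w)=\tfrac12|z+w|^4-\tfrac12|z|^4-2\RE\big(|z|^2z\bar w\big)+2\RE(z_{\rm res}\bar w).
\]
The difference $\mathcal G-\frac12|w|^4$ is a polynomial in $(w,\bar w)$ with terms of degree $1$, $2$ and $3$. Its coefficients and their first derivatives in $(t,x)$ are $O(e^{-P/2})$ in degree $1$, and $O(a^{1/2})$ in degrees $2$ and $3$.

All integrals below are over the box, with normalized measure. By symmetry, $L^p$ norms on the box and on $\T^d$ agree. Let $x'_j=x_j-\pi/2$, and define
\begin{gather*}
 V_0=\int\Big(\tau+\sum_{j\in\cO}\frac{(x'_j)^2}{\theta_j}\Big)|w|^2,\qquad V_1=4\IM\int\bar w\sum_{j\in\cO}x'_j\partial_jw,\\
 \mathcal E=\langle-\Delta w,w\rangle-\int\mathcal G,\qquad \mathcal E_\perp=\langle-\Delta w,w\rangle-\sum_{j\in\cO}\theta_j\|\partial_jw\|_{L^2}^2\ge0 .
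\end{gather*}
The equation gives
\[
 \dot V_1=-4\RE\int(\Delta\bar w+\partial_w\mathcal G)\Big(2\sum_{j\in\cO}x'_j\partial_jw+Dw\Big).
\]
We integrate by parts, using that $w$ and $\mathcal G$ vanish on the boundary and that $\|w\|_{L^2}\le1$. With
\[
 \mathcal R=a^{1/2}\big(\|w\|_{L^2}^2+\|w\|_{L^2}\|w\|_{L^4}^2\big)+e^{-P/2},
\]
we obtain $\dot V_0=V_1+O(\mathcal R)$, $\dot{\mathcal E}=O(\mathcal R)$, and
\[
 \dot V_1=8\mathcal E-8\mathcal E_\perp-\mathcal B-(2D-4)\|w\|_{L^4}^4+O(\mathcal R).
\]
Here $\mathcal B\ge0$ is a fixed positive combination of the integrals of $|\partial_jw|^2$ over the faces $x_j\in\{0,\pi\}$, $j\in\cO$.

Let $\Psi(\sigma)=\int_0^\sigma\phi$. For $0\le\sigma\le t_0$,
\[
 0\le\Psi\le\phi\le\phi'\le1,\qquad(\phi')^2\le\frac{4\phi}\tau,\qquad\phi''=\frac{2\tau^2}{(\sigma+\tau)^3}\ge\tau^2 .
\]
The quantity $\mathcal P=\phi'V_0+\phi V_1+8\Psi\mathcal E$ vanishes at $t=T$. Integrating its derivative gives
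\begin{equation}\label{eq:P}
 \mathcal P(T-t_0)=\int_{T-t_0}^T\Big(\phi''V_0+\phi\big(8\mathcal E_\perp+\mathcal B+(2D-4)\|w\|_{L^4}^4\big)+O(\phi'\mathcal R)\Big)dt .
\end{equation}
The error term is at most $\phi\|w\|_{L^4}^4+C(a^{1/2}+a/\tau)\|w\|_{L^2}^2+Ce^{-P/2}$. On the other hand $\phi''V_0\ge\tau^3\|w\|_{L^2}^2$, and $a^{1/2}\ll\tau^3$. So it remains to prove that $\mathcal P(T-t_0)\le C\eps^2\tau\log N$.

By convexity of $|\cdot|^4$, we have $\int\mathcal G\ge-Ce^{-P/2}$. The rest of $\mathcal P$ is a quadratic form $\mathcal P_2(w)$, bounded by $C\|w\|_{H^1}^2\lesssim N^6\|w\|_X^2$. By \eqref{eq:incoming}, at time $T-t_0$,
\[
 \mathcal P_2(w)=\eps^2\mathcal P_2(f)+O(N^{-14}\eps^2).
\]
To compute $\mathcal P_2(f)$, apply \eqref{eq:P} to the free wave $f$, for which the quartic term and the error are absent. For $f$, we have $\mathcal E_\perp\lesssim N^2$, and Lemma~\ref{lem:f} gives $V_0\lesssim\tau+\sigma^2/\tau$ and $\mathcal B\lesssim1$. Hence $\mathcal P_2(f)\lesssim\tau\log N+t_0^2N^2\lesssim\tau\log N$.
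\end{proof}

\subsection{Conclusion}

\begin{proposition}\label{prop:final}
Let $u$ be the solution with datum \eqref{eq:data}.\\
$1.$ If $\lambda=-1$, then $T^*(u_0)\le T$.\\
$2.$ For both signs, $\|u(t)\|_{L^\infty}>N$ for some $0\le t<T^*(u_0)$.
\end{proposition}

\begin{proof}
Let $I(t)=\langle w(t),f(t)\rangle$. By \eqref{eq:incoming}, $I(T-t_0)=\eps(1+o(1))$.

Suppose that $\lambda=-1$ and $T^*(u_0)>T$, so that Lemma~\ref{lem:virial} applies. For $\sigma\ge\tau$ we have $\phi\ge\sigma/2$. So there is a time $t_*$ with $T-t_*\in[P\tau,2P\tau]$ and
\[
 \|w(t_*)\|_{L^4}^4\lesssim\frac{\eps^2\log N}{P^2\tau}.
\]
Since $\|f\|_{L^2}=1$, we have $\|f\|_{L^{4/3}}^4\le\|f\|_{L^1}^2$ and $\|f\|_{L^4}^4\le\|f\|_{L^\infty}^2$. By \eqref{eq:fbounds} and \eqref{eq:size},
\[
 |I(t_*)|^4\lesssim\frac{\eps^2\log N}{P^2\tau}\cdot\frac{P^D}{\cV}=\frac{\eps^4\log N}{P^2}.
\]
Thus $I(t_*)=o(\eps)$. On the other hand, the equation for $w$ gives
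\[
 |\dot I|\lesssim\|w\|_{L^4}^3\|f\|_{L^4}+a\|w\|_{L^2}^2\|f\|_{L^\infty}+a\|w\|_{L^2}+e^{-P/2}.
\]
We integrate over $[T-t_0,t_*]$. By H\"older's inequality and Lemma~\ref{lem:virial}, the fourth power of the integral of the first term is
\[
 \lesssim(\eps^2\tau\log N)^3\int_{P\tau}^\infty\cV\Big(\frac{\tau\log N}\sigma\Big)^D\frac{d\sigma}{\sigma^3}\lesssim\frac{\eps^4(\log N)^{D+3}}{P^2}.
\]
By Lemma~\ref{lem:virial} and $\|f\|_{L^\infty}\lesssim\cV^{1/2}$, the other terms contribute $\lessapprox a\eps$. Hence $I(t_*)=\eps(1+o(1))$. This contradiction proves the first point.

If the second point fails, then $u$ is global and $|u|\le N$. Then
\[
 \|(i\partial_t+\Delta)w\|_{L^2}\lesssim N^2\|w\|_{L^2}+e^{-P/2}.
\]
Since $N^2t_0\to0$, Gronwall's lemma gives $I(T)=\eps(1+o(1))$. But \eqref{eq:fbounds} gives $|I(T)|\le\|w(T)\|_{L^\infty}\|f(T)\|_{L^1}\lesssim N\cV^{-1/2}=o(\eps)$, again a contradiction.
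\end{proof}

\begin{proof}[Proof of Theorems~\ref{theo:main} and \ref{theo:instab}]
Given a large dimension $d$, take $K=\lfloor\sqrt{d/500}\rfloor$. The torus of \S\ref{sec:res} has dimension at most $d$. We complete it with circles, on which the solutions do not depend. For a suitable absolute constant $c$ we have $s=cd^{3/2}\le K^3/12$. Let $P\to\infty$. By \eqref{eq:small}, $\|u_0\|_{H^s}\lesssim a\to0$. Moreover $T\le a^{-41/20}$, since $K$ is large. Proposition~\ref{prop:final} thus gives the conclusions of both theorems on this torus.

Write this torus as $\R^d/\Gamma$, with the Euclidean metric and $\Gamma=B\Z^d$. The lattices $\Gamma'=BM\Z^d$, with $M\in GL_d(\mathbb Q)$, are dense. For each of them there is an integer $k\ge1$ such that $k\Gamma'\subset\Gamma$. If $u$ solves \eqref{eq:nls} on $\R^d/\Gamma$, then $ku(k^2t,kx)$ solves it on $\R^d/\Gamma'$. Norms and lifespans change by factors independent of $P$. So both conclusions hold for all these lattices, and Theorem~\ref{theo:main} is proved.

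Finally, for $n\ge1$, consider the lattices for which some smooth solution satisfies $\|u(0)\|_{H^s}<1/n$ and $\|u(t)\|_{L^\infty}>n$ at some positive time of its lifespan. We have just seen that this set is dense. It is open, because on a compact interval of existence a smooth solution on $\T^d$ depends continuously on the form $Q$. The intersection of these sets over $n$ is a dense $G_\delta$, which proves Theorem~\ref{theo:instab}.
\end{proof}

\end{document}
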